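\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{strat}[thm]{Strategy}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cN}{\mathcal N}
\newcommand{\Acl}{\mathcal A^{2,\mathrm{cl}}}
\newcommand{\B}{\mathrm B}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
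\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ch}{ch}

\title[Universality of DT theory for $3$-manifolds]{Universality of cohomological Donaldson--Thomas theory for local systems on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomological Donaldson--Thomas invariants of local systems on $3$-manifolds contain those of every oriented d-critical quotient stack over $\Qb$. Any such stack receives a smooth map from a union of connected components of the $\SL_N$-character variety of a hyperbolic homology sphere. The map preserves d-critical structures and orientations, and its fibres are rationally acyclic in any prescribed range of degrees. This applies to semistable sheaves and stable pairs on projective Calabi--Yau threefolds and to all quivers with potential. The proof lifts d-critical structures to algebraic $K_3$ and then performs Dehn surgery in algebraic families.
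\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\Loc_N(M)$ for the stack of $\SL_N(\C)$-local systems on a closed connected oriented $3$-manifold $M$. Poincar\'e duality and Reidemeister torsion produce a perverse sheaf $\varphi_M$ on it, the \emph{Donaldson--Thomas (DT) sheaf} \cite{PTVV,BBBJ,NS}. The same construction applies to moduli of sheaves on a Calabi--Yau threefold and to representations of a quiver with potential.

Kaubrys \cite{Kau} computed $H^*(\Loc_N(T^3),\varphi_{T^3})$ by comparing local systems on the $3$-torus with representations of the tripled Jordan quiver. This raises the question of which DT theories can be compared with a $3$-manifold, and whether $3$-manifolds have special properties, such as the purity found for $T^3$. Character varieties look very special: they are affine and are cut out by relations in a group. We show that they nevertheless reproduce the DT sheaves and the DT cohomology of all the standard moduli problems over $\Qb$, including the projective ones and those with positive-dimensional stabilisers.

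\subsection{Background in DT theory}
A \emph{d-critical structure} \cite{Joy} on a scheme or Artin stack $\fX$ records how $\fX$ is locally the critical locus of a function. An \emph{orientation} is a square root of its virtual canonical bundle $K_{\fX}$. These two pieces of data determine the DT sheaf $\varphi_{\fX}$, which is locally a sheaf of vanishing cycles. Both can be pulled back along a smooth map $p\colon Y\to\fX$ of relative dimension $d$, and then
\begin{equation}\label{eq:pullback}
\varphi_Y\cong p^*\varphi_{\fX}[d]
\end{equation}
by \cite[Proposition 4.5, Theorem 4.8]{BBBJ}. Sheaves have rational coefficients throughout.

\subsection{Approximation by character varieties}
By a \emph{quotient stack} we mean $[R/G]$, where $R$ is a quasi-projective scheme with a linearised action of a linear algebraic group $G$. We call a smooth surjective map of constant relative dimension \emph{$m$-acyclic} if each of its fibres has the rational homology of a point in degrees at most $m$.

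\begin{thm}[Universality]\label{thm:main}
Let $\fX$ be a d-critical quotient stack over $\Qb$, choose an orientation of $\fX_\C$, and let $m\geq0$. For every sufficiently large $N$ there exist
\begin{enumerate}
\item a closed hyperbolic integral homology $3$-sphere $M$,
\item an affine scheme $Y$ with an open and closed immersion $Y\times\B\mu_N\to\Loc_N(M)$,
\item an $m$-acyclic map $p\colon Y\to\fX_\C$,
\end{enumerate}
such that the oriented d-critical structures induced on $Y$ by $\Loc_N(M)$ and by $\fX_\C$ are isomorphic. In particular $\varphi_M|_Y\cong p^*\varphi_{\fX}[d]$, where $d$ is the relative dimension of $p$.
\end{thm}

Thus $Y$ is a union of connected components of the character scheme, and it consists of irreducible local systems. Since $Y$ is affine, $p$ cannot be an isomorphism in general. It plays the part of the finite-dimensional approximations used to define equivariant cohomology \cite{BL,Tot}.

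\subsection{Calabi--Yau threefolds, quivers and purity}

\begin{cor}[DT cohomology]\label{cor:coh}
Let $\fX$ be as in Theorem \ref{thm:main} and let $j\in\Z$. Then $M$, $N$ and $Y$ can be chosen so that
\[
p^*\colon H^i(\fX_\C,\varphi_{\fX})\xrightarrow{\ \sim\ }H^{i-d}(Y,\varphi_M)\qquad\text{for all }i\leq j .
\]
The target is a direct summand of $H^{i-d}(\Loc_N(M),\varphi_M)$. If $\fX$ is a scheme and $j$ is large, this accounts for all of its DT cohomology.
\end{cor}

The corollary applies to stacks of Gieseker semistable sheaves with fixed Hilbert polynomial, to Hilbert schemes of curves and points, and to moduli of stable pairs, on any smooth projective Calabi--Yau threefold over $\Qb$ with $H^1(\mathcal O)=0$. These are d-critical by \cite{PTVV,BBBJ} and orientable by \cite{JU}. It also applies to every dimension vector of every quiver with potential over $\Qb$, symmetric or not.

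The computation for $T^3$ in \cite{Kau} begins by showing that the direct image of the DT sheaf on the character variety is a sum of shifted intersection complexes. No such structure theorem holds for general $M$.

\begin{cor}[Failure of purity]\label{cor:bad}
Each of the following happens for some closed hyperbolic integral homology sphere $M$ and some $N$.
\begin{enumerate}
\item The direct image of $\varphi_M$ on the character variety is not a direct sum of shifted simple perverse sheaves.
\item Given a smooth connected projective variety $X$ over $\Qb$, the character variety has a smooth connected component $Y$ with $H^i(Y,\Q)\cong H^i(X_\C,\Q)$ as Hodge structures for all $i\leq 2\dim X$.
\end{enumerate}
\end{cor}

\subsection{Algebraic \texorpdfstring{$K_3$}{K3} and surgery}
There are two ingredients in the proof. The first says that every d-critical structure on an affine scheme is of Chern--Simons type.

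\begin{thm}[= Theorem \ref{thm:K3}]
Let $A$ be a $\Q$-algebra of finite type and let $s$ be a d-critical structure on $\Spec A$. For $N\gg0$ there are a closed oriented $3$-manifold $M$ and a homomorphism $\pi_1M\to\SL_N(A)$ along which the d-critical structure of $\Loc_N(M)$ pulls back to $s$.
\end{thm}

We deduce this by lifting $s$ to $K_3(A)$, using the descent theorem of Corti\~nas--Haesemeyer--Schlichting--Weibel \cite{CHSW}. It gives a closed immersion of $\Spec A$ into a character scheme, which is usually far from open.

The second ingredient removes the unwanted deformations by Dehn surgery. A single link has to work at all points of $\Spec A$ at once, although the number of unwanted deformations jumps. This requires a certain quadratic form, on a vector space of varying dimension, to be nondegenerate everywhere. We therefore replace $\Spec A$ by a space parametrising such forms, and do the tautological surgery over that space. If the forms are taken on the tautological bundle of a Lagrangian Grassmannian, the fibres approximate $\mathrm{Sp}/\mathrm{O}$, which is rationally acyclic.

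\subsection{Relation to the work of Kapovich--Millson and Rapinchuk}
The closest earlier result is that of Kapovich--Millson \cite{KM}. They show that every germ of a scheme over $\Q$ at a rational point occurs, up to a smooth factor, in the $\SL_2$-character scheme of a closed $3$-manifold, with no orientability requirement. For oriented manifolds only critical germs can occur at irreducible local systems. Theorem \ref{thm:main} implies that in large rank they all do, up to a smooth factor. For non-reduced examples on small Seifert manifolds see \cite{Det}. The main content of our theorem is global: germs, or even Zariski open subsets, do not determine DT cohomology. Rapinchuk \cite{Rap} proved a global universality theorem for character varieties of finitely generated groups. From that work we borrow the idea of using the rigidity of elementary matrix groups.

The passage from $K$-theory to the symplectic forms on character stacks is in \cite{PTVV,Saf}, and we run it backwards. The use of cdh descent one Hodge weight at a time is in the spirit of \cite{EM}. Our surgery adapts the methods of \cite{KeM,Wall,CS}. Hyperbolicity comes from \cite{AKMR}.

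\subsection{Relation to integrality and Langlands duality}
Since \cite{Kau}, cohomological integrality has been extended to large classes of stacks \cite{BDIKP}, and renormalised DT cohomology in degree zero has been identified with completed generic skein modules \cite{GS}. Integrality reduces DT cohomology to BPS cohomology, and on the irreducible locus the BPS sheaf is just the DT sheaf. Our theorem therefore concerns exactly the part that integrality leaves undetermined.

The theorem has the following limits. The rank $N$ depends on $\fX$ and $m$. We do not control the other components of $\Loc_N(M)$, and we claim no compatibility with Hall products. We also make no claim about the Langlands duality conjecture stated in \cite{Kau}.

\section{Preliminaries on d-critical loci and DT sheaves}

\begin{notation}
The letters $A$ and $B$ denote commutative $\Q$-algebras of finite type, and $A_\C=A\otimes_\Q\C$. A \emph{complex point} of $A$ is a homomorphism $y\colon A\to\C$, and a subscript $y$ denotes base change along it. All $3$-manifolds are closed, connected and oriented, and $N\geq3$.
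\end{notation}

\subsection{D-critical loci}
Let $X=\Spec R/I$ with $R$ smooth over a field of characteristic $0$. The sections of Joyce's sheaf $S_X$ are the $f\in R/I^2$ with $df\in I\Omega_R$, and $S^0_X$ consists of those which are nilpotent on $X$. A d-critical structure is a section of $S^0_X$ which is locally represented by a function with critical locus $X$.

Let $\Fil^2_X$ be the second step of the Hodge filtration on the Hodge-completed derived de Rham complex $\mathrm{dR}_X$. The space $\Acl(X,n)$ of closed $2$-forms of degree $n$ is the space attached to $\Fil^2_X[n+2]$. We have $\Gamma(X,S_X)=H^0(\mathrm{dR}_X/\Fil^2_X)$, so there is a connecting map
\begin{equation}\label{eq:delta}
\delta\colon\Gamma(X,S^0_X)\to H^1(\Fil^2_X)=\pi_0\Acl(X,-1).
\end{equation}
It is natural in $X$ and in the ground field. Over $\C$ it is an isomorphism, and the d-critical structure on the truncation of a $(-1)$-shifted symplectic stack corresponds to the restriction of the symplectic form. See \cite[Section 3]{KPS} and \cite[Section 4]{Kau}.

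A d-critical scheme $X$ over a number field $k\subset\C$ can be regarded as a d-critical scheme over $\Q$, because differentials over $k$ and over $\Q$ agree. Then $X\otimes_k\C$ is open and closed in $X\otimes_\Q\C$, and the remaining pieces are its Galois conjugates.

\begin{lem}\label{lem:open}
Let $i\colon(X,s)\to(X',s')$ be a closed immersion of complex d-critical schemes with $i^*s'=s$. If $T_xX=T_xX'$, then $i$ is an isomorphism near $x$.
\end{lem}

\begin{proof}
By \cite[Proposition 2.7]{Joy}, if a d-critical scheme is embedded near $x$ in a smooth scheme $U$ with the same tangent space at $x$, then it is the critical locus near $x$ of \emph{any} function on $U$ representing its d-critical structure. Choose such a $U$ for $X'$ and a function $f$ representing $s'$. Then $U$ and $f$ also serve for $X$. Hence $X=\crit f=X'$ near $x$.
\end{proof}

The pullback of an orientation with line bundle $L$ along a smooth map $p\colon Y\to X$ has line bundle $p^*L\otimes\det\Omega_{Y/X}$ on $Y_{\mathrm{red}}$. An orientation of $Y$ with trivial line bundle is given by a trivialisation of $K_Y$. Two such orientations are isomorphic if the ratio of the trivialisations is a square.

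\subsection{Orientation data for 3-manifolds}
We use the trace form on $\mathfrak{sl}_N$. The cotangent complex of the derived enhancement of $\Loc_N(M)$ at a local system $y$ is $C_*(M;V_y)[-1]$, where $V_y$ is the adjoint local system. The cells of $M$ trivialise its determinant. This trivialisation $\tau_M$ is the Reidemeister torsion, and it defines the orientation of $\Loc_N(M)$, with trivial line bundle. See \cite{NS} and \cite[Section 6.1]{Kau}.

\begin{remark}\label{rem:torsion}
Let $Y\to\Loc_N(M)$ be \'etale and let $h\colon M'\to M$ have degree one. Suppose that $h_*\colon C_*(M';V_y)\to C_*(M;V_y)$ is a quasi-isomorphism for all $y\in Y(\C)$. Then pullback along $h$ is a symplectic map of derived stacks which is \'etale along $Y$. So $M$ and $M'$ induce the same d-critical structure on $Y$. By the definition of torsion, the value of $\tau_{M'}/\tau_M$ at $y$ is the torsion of $h_*$, up to sign and a fixed convention for inverses.
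\end{remark}

\subsection{Acyclic maps}

\begin{lem}\label{lem:acyclic}
Let $p\colon Y\to\fX$ be $m$-acyclic and let $\mathcal F$ be a constructible complex on $\fX$ in degrees $\geq a$. Then $H^i(\fX,\mathcal F)\to H^i(Y,p^*\mathcal F)$ is bijective for $i\leq a+m$. A composite of $m$-acyclic maps is $m$-acyclic.
\end{lem}

\begin{proof}
The stalks of $p_!\Q[2d]$ compute the homology of the fibres. So the fibre of the trace map $p_!\Q[2d]\to\Q$ lies in degrees $\leq-m-1$. Since $p$ is smooth, $p_*p^*\mathcal F=R\mathcal Hom(p_!\Q[2d],\mathcal F)$. Hence the cone of $\mathcal F\to p_*p^*\mathcal F$ lies in degrees $\geq a+m+1$. For the last claim apply this to the constant sheaf on each fibre of the second map.
\end{proof}

By an \emph{affine bundle} we mean a torsor under a vector bundle.

\begin{lem}\label{lem:jou}
Let $T\to S$ be smooth of constant relative dimension, with $T$ quasi-projective, and let $\mathcal G$ be a vector bundle of constant rank on $T$. There is a composite of affine bundles $T'\to T$ such that $T'$ is affine and $[\Omega_{T'/S}]-[\mathcal G]\in\Z[\mathcal O]$ in $K_0(T')$.
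\end{lem}

\begin{proof}
By \cite{Jou} there is an affine bundle $T_1\to T$ with $T_1$ affine. On $T_1$ the class $[\mathcal G]-[\Omega_{T_1/S}]$ is represented, modulo $\Z[\mathcal O]$, by a vector bundle $\mathcal E$. Let $T'$ be the total space of $\mathcal E^\vee$.
\end{proof}

\section{Families of local systems}

A \emph{lattice} in $A$ is a finitely generated subring $A_\Z$ which contains $1/(2N)$ and spans $A$ over $\Q$. Given a lattice, let $\Gamma=E_N(A_\Z)$ be the group generated by the matrices $e_{ij}(a)=1+aE_{ij}$ with $a\in A_\Z$ and $i\neq j$. The relations $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$, for distinct $i,j,k$, show that $\Gamma$ is finitely generated and perfect. Put $V_\Z=\mathfrak{sl}_N(A_\Z)$ and $V=\mathfrak{sl}_N(A)$. The trace form $(-,-)$ is unimodular on both.

\begin{defn}[Families]
A \emph{family over $A$} is a $3$-manifold $M$ with a surjection $\rho\colon\pi_1M\to E_N(A_\Z)$, for some lattice $A_\Z$. It defines a map $\Spec A_\C\to\Loc_N(M)$. We write $\cs(M,\rho)\in\Gamma(\Spec A_\C,S^0)$ for the pullback of the d-critical structure.
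\end{defn}

\begin{lem}\label{lem:end}
The augmentation ideal of $\Z\Gamma$ surjects onto $\End_{A_\Z}(V_\Z)$. In particular it contains an element $\epsilon$ acting as the identity, and $H_0(\Gamma;V_\Z)=0$.
\end{lem}

\begin{proof}
Identify $\End(V_\Z)$ with $V_\Z\otimes V_\Z$ by the trace form. The element $e_{ij}(a)+e_{ij}(-a)-2$ of $\Z\Gamma$ acts by $v\mapsto-2a^2E_{ij}vE_{ij}$, that is, as $-2a^2E_{ij}\otimes E_{ij}$. The elements $2a^2$ generate $A_\Z$ additively, so the image contains $A_\Z E_{ij}\otimes E_{ij}$.

The image is stable under left and right multiplication by $\Gamma$. Moreover the $\Gamma$-orbit of $A_\Z E_{ij}$ generates $V_\Z$ additively: it contains every $aE_{kl}$ with $k\neq l$, and $e_{ij}(1)$ sends $aE_{ji}$ to $a(E_{ji}+E_{ii}-E_{jj}-E_{ij})$. So the image is everything.
\end{proof}

Since $H_0$ vanishes, the formation of $H_1(\Gamma;V)$, and of $H_1(M;V)$ for a family, commutes with arbitrary base change.

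\begin{lem}[Rigidity]\label{lem:rigid}
There is a natural isomorphism $H_1(\Gamma;V)\cong\Omega_A$.
\end{lem}

\begin{proof}
For an $A$-module $P$ we have $\Hom_A(H_1(\Gamma;V),P)=H^1(\Gamma;V\otimes P)$. This group classifies lifts $\tilde\rho\colon\Gamma\to\SL_N(A\oplus P)$ to the square-zero extension, up to conjugation by $V\otimes P$. A derivation $A\to P$ gives such a lift. We show that $\Der(A,P)\to H^1(\Gamma;V\otimes P)$ is bijective. It is injective because $V\otimes P$ has no $\SL_N(\Z)$-invariants.

For surjectivity we use $H^1(\SL_N(\Z);\mathfrak{sl}_N(\Q))=0$, which holds for $N\geq3$ \cite[Section 16]{BMS}. It lets us assume that $\tilde\rho$ is the inclusion on $\SL_N(\Z)$. Then $\tilde\rho(e_{ij}(a))$ commutes with $E_{kl}$ whenever $k\neq j$, $l\neq i$ and $k\neq l$. This forces it to have the form $\alpha+\beta E_{ij}$ with $\alpha,\beta\in A\oplus P$. As $\alpha^N=1$ and $\alpha\equiv1$ modulo $P$, we get $\alpha=1$. So
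\[
\tilde\rho(e_{ij}(a))=e_{ij}(a+D_{ij}a)
\]
with $D_{ij}$ additive and $D_{ij}1=0$. The commutator relations give $D_{ik}(ab)=aD_{jk}b+bD_{ij}a$. Setting $a=1$ or $b=1$ shows that all the $D_{ij}$ coincide, and their common value is a derivation.
\end{proof}

Let $(M,\rho)$ be a family and put $\Delta=\ker\rho$. A loop $\gamma\in\Delta$ defines a map
\[
b_\gamma\colon V_\Z\to H_1(M;V_\Z),\qquad v\mapsto[v\otimes\gamma].
\]
Let $\cN_\Z$ be the submodule generated by the images of these maps, and put $\cN=\cN_\Z\otimes\Q$. The five-term exact sequence of $\Delta\to\pi_1M\to\Gamma$ and Lemma \ref{lem:rigid} give an exact sequence
\begin{equation}\label{eq:conormal}
0\to\cN\to H_1(M;V)\to\Omega_A\to0 .
\end{equation}

\begin{lem}\label{lem:loops}
Every $A_\Z$-linear map $V_\Z\to\cN_\Z$ equals $b_\gamma$ for some $\gamma\in\Delta$.
\end{lem}

\begin{proof}
As $V_\Z$ is free, such a map can be written as $\sum b_{\gamma_i}\circ\phi_i$ with $\phi_i\in\End(V_\Z)$. The assignment $\gamma\mapsto b_\gamma$ is additive, and conjugating $\gamma$ precomposes $b_\gamma$ with an element of $\Gamma$. Now apply Lemma \ref{lem:end}.
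\end{proof}

We say that the family is \emph{\'etale} at a complex point $y$ if $H_1(M;V_y)\to\Omega_{A,y}$ is bijective. This map is the codifferential of $\Spec A_\C\to\Loc_N(M)$.

\begin{prop}\label{prop:component}
Suppose that $\cs(M,\rho)$ is a d-critical structure. Then the points where the family is \'etale are the complex points of an open subscheme $U\subset\Spec A$, and
\[
(U\otimes_\Q\C)\times\B\mu_N\to\Loc_N(M)
\]
is an open immersion. If $U=\Spec A$, it is also a closed immersion.
\end{prop}

\begin{proof}
The map from $\Spec A_\C$ to the character scheme is a closed immersion, because $\tr(e_{12}(a)e_{21}(1))=N+a$. It lands in the irreducible locus, since $\Gamma\supset\SL_N(\Z)$. Over that locus $\Loc_N(M)$ is a $\mu_N$-gerbe. Hence the locus is a d-critical scheme with cotangent spaces $H_1(M;V_y)$.

By Lemma \ref{lem:open}, the family is \'etale at $y$ exactly when the closed immersion is an isomorphism near $y$. This is an open condition. It is invariant under $\operatorname{Aut}(\C)$, so it is defined over $\Q$. Finally, the family trivialises the gerbe.
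\end{proof}

\section{D-critical structures and algebraic \texorpdfstring{$K_3$}{K3}}

The trace form is a closed $2$-form of degree $2$ on $\B\SL_N$, defined over $\Q$. Evaluating it on $A$-points gives a map of spaces $\B(\SL_N(A))\to\Acl(\Spec A,2)$. By adjunction we get a chain map $C_*(\B(\SL_N(A)))\to\Fil^2_A[4]$, and so a homomorphism
\[
c_N\colon H_3(\SL_N(A);\Z)\to H^1(\Fil^2_A).
\]
The symplectic form on the derived enhancement of $\Loc_N(M)$ is obtained by pulling back the trace form and integrating over $[M]$ \cite[Theorem 2.5]{PTVV}. Therefore
\begin{equation}\label{eq:cs}
\delta\cs(M,\rho)=c_N(\rho_*[M])\quad\text{after extending scalars to }\C .
\end{equation}
In particular $\cs(M,\rho)$ depends only on $\rho_*[M]\in H_3(\Gamma;\Z)$.

\begin{thm}\label{thm:K3}
Let $s\in\Gamma(\Spec A,S^0)$. For every sufficiently large $N$ there is a family $(M,\rho)$ over $A$ with $\cs(M,\rho)=s$.
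\end{thm}

\begin{proof}
We use two facts about the Chern character $\ch\colon K\to\HN$ to negative cyclic homology over $\Q$, on schemes of finite type over $\Q$.
\begin{enumerate}
\item There is a natural decomposition $\HN\simeq\prod_p\Fil^p[2p]$, by the Hochschild--Kostant--Rosenberg theorem \cite{TV}.
\item The fibre $K^{\inf}$ of $\ch$ satisfies cdh descent \cite[Theorem 4.6]{CHSW}.
\end{enumerate}
By (2), the composite $\Fil^2[4]\to\HN\to\Sigma K^{\inf}$ factors through the cdh-fibrant replacement of $\Fil^2[4]$. On a smooth affine scheme $\Fil^2=\Omega^{\geq2}$ has no cohomology in degrees less than $2$. By resolution of singularities every scheme of finite type is cdh-locally smooth. So the cdh cohomology sheaves of $\Fil^2$ vanish in degrees less than $2$, and $H^1_{\mathrm{cdh}}(\Spec A,\Fil^2)=0$.

It follows that the summand $H^1(\Fil^2_A)$ of $\HN_3(A)$ maps to zero in $K_2^{\inf}(A)$. Hence the weight two component
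\begin{equation}\label{eq:onto}
\ch_2\colon K_3(A)\to H^1(\Fil^2_A)\quad\text{is surjective.}
\end{equation}

Next we compare $\ch_2$ with $c_N$. The composite
\[
\B(\SL_N(A))\to\Omega^\infty K(A)\xrightarrow{\ch_2}\Acl(\Spec A,2)
\]
is natural in $A$. By the Yoneda lemma it is a point of
\[
\operatorname{Tot}\Acl(\SL_N^{\times\bullet},2)=\Acl(\B\SL_N,2).
\]
The components of this space are the invariant quadratic forms on $\mathfrak{sl}_N$ \cite[Section 1.2]{PTVV}. So the composite is $\kappa$ times the trace form, for some $\kappa\in\Q$. Restricting along $\SL_N\subset\SL_{N+1}$ shows that $\kappa$ is independent of $N$.

Now $K_3(A)=\pi_3\B E(A)^+$, where $E(A)=\bigcup_N E_N(A)$. The Hurewicz image of $\xi\in K_3(A)$ lies in $H_3(E(A);\Z)$. For all large $N$ it comes from a class $\bar\xi\in H_3(E_N(A_\Z);\Z)$, for some lattice, and then $\ch_2(\xi)=\kappa\,c_N(\bar\xi)$. Applying \eqref{eq:onto} to $\Q[x]/(x^2)$, where $\delta(x^3)\neq0$, shows that $\kappa\neq0$.

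Choose $\xi$ with $\ch_2(\xi)=\kappa\,\delta s$, so that $c_N(\bar\xi)=\delta s$. Every three-dimensional integral homology class is represented by a $3$-manifold, so $\bar\xi=\rho_*[M]$ for some $\rho\colon\pi_1M\to\Gamma$. Connected sums with copies of $S^1\times S^2$ make $\rho$ surjective and do not change this class. We conclude by \eqref{eq:cs}.
\end{proof}

\section{Surgery on families}

\subsection{Surgery data}
Let $(M,\rho)$ be a family over $A$. Choose a cell structure on $M$ with a single $3$-cell. Choose also a chain-level representative
\[
\langle-,-\rangle\colon C_i(M;V_\Z)\times C_{3-i}(M;V_\Z)\to A_\Z
\]
of the intersection pairing. If $y$ is a complex point and $z=\partial v$ is a boundary in $C_1(M;V_y)$, put
\[
\beta_y(z)=\langle v,z\rangle .
\]
This does not depend on $v$, because cycles pair trivially with boundaries. So $\beta_y$ is a quadratic form on the space of $1$-boundaries. We write $Z_1$ for $1$-cycles.

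\begin{defn}[Surgery data]\label{def:datum}
Let $A\to B$ be smooth. A \emph{surgery datum} over $B$ is a triple $(F,b,c)$, where $F$ is a finitely generated projective $B$-module, $c$ is a quadratic form on $F$, and $b\colon F\to Z_1(M;V)\otimes_AB$ is a linear map whose composite to $\Omega_A\otimes_AB$ vanishes. For a complex point $y$ of $B$ put
\[
F_y^\circ=\ker\big(F_y\to H_1(M;V_y)\big),\qquad q_y=(\beta_y\circ b+c)|_{F_y^\circ}.
\]
The datum is \emph{effective} at $y$ if
\begin{enumerate}
\item $F_y\to H_1(M;V_y)\to\Omega_{A,y}$ is exact, and
\item $q_y$ is nondegenerate.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:surgery}
Let $L$ be a framed link in $M$ whose components represent $\gamma_1,\dots,\gamma_n\in\Delta$. Put $F=V_\Z^{\,n}$. Let $b\colon F\to Z_1(M;V_\Z)$ lift $(b_{\gamma_1},\dots,b_{\gamma_n})$, and let $c$ be any quadratic form on $F$. Then $L$ can be modified by crossing changes so that the following hold.
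\begin{enumerate}
\item For any two components, equal or not, the signed number of crossing changes between them is zero.
\item Let $W$ be the trace of the surgery on the new link. For every $y$, the intersection form on $H_2(W;V_y)$ is pulled back from $q_y$.
\item The surgered manifold is a family $(M',\rho')$ over $A$ with $\rho'_*[M']=\rho_*[M]$. It is \'etale exactly where $(F\otimes\Q,b,c)$ is effective.
\end{enumerate}
\end{lem}

\begin{proof}
The trace $W$ is $M\times[0,1]$ with $n$ two-handles attached, and $\rho$ extends over it. The map $\pi_1M'\to\pi_1W$ is onto, so $M'$ is a family. It is bordant to $M$ over $\B\Gamma$.

The complex $C_*(W;V_\Z)$ is equivalent to the mapping cone of $b$, and $C_*(W,M;V_\Z)=F[2]$. We write $2$-cycles of $W$ as pairs $(v,w)$, with $v$ a $2$-chain of $M$, $w\in F$ and $\partial v=b(w)$. Consider the intersection pairing between $C_*(W)$ and $C_*(W,M)$. Its restriction to $C_*(M)$ is homotopic to $\langle-,b(-)\rangle$, for the appropriate orientation of $W$. We extend this homotopy over the cone. The pairing then takes the form
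\begin{equation}\label{eq:pairing}
(v,w)\cdot w'=\langle v,b(w')\rangle+\ell(w,w')
\end{equation}
for some bilinear form $\ell$ on $F$ with values in $A_\Z$.

Push a finger of the component $L_i$ along a path and through the component $L_j$, carrying the framing along. The homotopy classes of the components do not change, so neither does the mapping cone. The number \eqref{eq:pairing} is the intersection number of a $2$-chain bounding $\sum w_iL_i$ with the framed push-off of $\sum w_j'L_j$. The finger move creates two new intersection points, so $\ell$ changes by
\[
\pm\big((gw_i,w_j')+(gw_i',w_j)\big).
\]
Here $g\in\Gamma$ is determined by the path, and any $g$ and either sign can be obtained. Compare the proof of \cite[Theorem 5.8]{Wall}. By Lemma \ref{lem:end}, and since $2$ is invertible, moves satisfying (1) can add any symmetric bilinear form to $\ell$. We use them to arrange that $\ell(w,w)=c(w)$.

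For each $y$ there is an exact sequence
\begin{equation}\label{eq:H2}
0\to H_2(M;V_y)\to H_2(W;V_y)\to F_y^\circ\to0 .
\end{equation}
The intersection form of $W$ is symmetric and descends to $F_y^\circ$. By \eqref{eq:pairing} its quadratic form is $q_y$. This proves (2).

By duality $H_2(W,M';V_y)=F_y^*$, so there is an exact sequence
\[
H_2(W;V_y)\xrightarrow{\theta}F_y^*\to H_1(M';V_y)\to H_1(W;V_y)\to0,
\]
in which $\theta$ is given by \eqref{eq:pairing}. The surjection from $H_1(M';V_y)$ to $\Omega_{A,y}$ factors through $H_1(W;V_y)=H_1(M;V_y)/b(F_y)$. So $M'$ is \'etale at $y$ if and only if condition (1) of Definition \ref{def:datum} holds and $\theta$ is onto. By Poincar\'e duality on $M$, the map $\theta$ sends $H_2(M;V_y)$ onto the annihilator of $F_y^\circ$. In view of \eqref{eq:H2}, $\theta$ is onto if and only if $q_y$ is nondegenerate.
\end{proof}

\begin{prop}[Surgery after base change]\label{prop:surgery}
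Let $(M,\rho)$ be a family over $A$ and let $A\to B$ be smooth. Let $(F,b,c)$ be a surgery datum over $B$ with $[F]-[\Omega_{B/A}]\in\Z[B]$ in $K_0(B)$. Then there is a family $(M',\rho')$ over $B$ which is \'etale exactly where the datum is effective, and for which $\cs(M',\rho')$ is the pullback of $\cs(M,\rho)$.
\end{prop}

\begin{proof}
First let $B=A$. Effectiveness is unchanged if we add to $F$ a free summand on which $b=0$ and $c$ is unimodular. It is also unchanged if we replace $(b,c)$ by $(tb,t^2c)$ for a positive integer $t$. So we may assume that $F=V^n$, that $b$ and $c$ are defined over $A_\Z$, and that the homology classes of $b$ lie in $\cN_\Z$. The claim then follows from Lemmas \ref{lem:loops} and \ref{lem:surgery} and equation \eqref{eq:cs}.

In general choose a lattice $B_\Z$ containing the image of $A_\Z$, and write $V_B=V\otimes_AB$. Let $M_1$ be the connected sum of $M$ with $g$ copies of $S^1\times S^2$, and send the new loops to generators of $E_N(B_\Z)$. This is a family over $B$, and its section $\cs$ is the pullback of $\cs(M,\rho)$.

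The $2$-skeleton of $M_1$ is the wedge of that of $M$ with $g$ circles and $g$ two-spheres. Since $H_0(M;V)=0$, we have
\[
Z_1(M_1;V_B)\cong Z_1(M;V_B)\oplus V_B^g,\qquad H_1(M_1;V_B)\cong H_1(M;V_B)\oplus V_B^g .
\]
On the complement of a ball in $M$, the intersection pairings of $M$ and $M_1$ are chain homotopic. So we can choose the pairing of $M_1$ to agree with that of $M$ on the $2$-skeleton of $M$.

The sequence $0\to\Omega_A\otimes B\to\Omega_B\to\Omega_{B/A}\to0$ is split exact. By \eqref{eq:conormal} for $M_1$, the map $V_B^g\to\Omega_{B/A}$ is onto. Its kernel $P$ is projective, and $F\oplus P$ is stably free by hypothesis. Lift the induced map $P\to\Omega_A\otimes B$ to a map $u\colon P\to Z_1(M;V_B)$. Then
\[
F_1=F\oplus P,\qquad b_1(f,w)=(b(f)-u(w),\,w),\qquad c_1(f,w)=c(f)
\]
is a surgery datum for $M_1$.

At a point $y$, the kernel of $H_1(M_1;V_y)\to\Omega_{B,y}$ is the direct sum of $b_1(P_y)$ and the kernel of $H_1(M;V_y)\to\Omega_{A,y}$. Moreover $F_{1,y}^\circ=F_y^\circ$, with the same quadratic form. So the two data are effective at the same points, and we apply the first case to $M_1$.
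\end{proof}

\subsection{Homology spheres, orientations and hyperbolicity}

\begin{prop}\label{prop:improve}
Suppose there is a family over $A$ which is \'etale everywhere and whose section $s=\cs$ is a d-critical structure.
\begin{enumerate}
\item There is such a family $(M,\rho)$, with the same $s$, in which $M$ is an integral homology sphere.
\item Let $(M,\rho)$ be as in (1) and let $u\in A^\times$. There is such a family $(M',\rho')$, with the same $s$, in which $M'$ is a hyperbolic integral homology sphere and $\tau_{M'}/\tau_M$ is a locally constant multiple of $u^{\pm1}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $\Gamma$ is perfect, any class $\eta\in H_1(M;\Z)$ is represented by some $\gamma\in\Delta$. Replace $\gamma$ by $(1-\epsilon)\gamma$ in the $\Z\Gamma$-module $\Delta^{\mathrm{ab}}$, with $\epsilon$ as in Lemma \ref{lem:end}. This keeps the class $\eta$ and makes $b_\gamma=0$. Apply Lemma \ref{lem:surgery} to a knot representing $\gamma$, with any framing, taking $b=0$ and $c$ unimodular. The new family is again \'etale everywhere. If $M$ is a rational homology sphere, the crossing changes preserve the rational self-linking number $t$ of the framed knot.

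We can now argue as in \cite[Sections 5 and 6]{KeM}. If $\eta$ generates an infinite cyclic direct summand, surgery replaces $H_1(M;\Z)$ by its quotient by $\eta$. So we can make $H_1(M;\Z)$ finite without changing its torsion subgroup.

Suppose then that $H_1(M;\Z)$ is finite and $\eta\neq0$. Choose the framing so that $|t|\leq1/2$. If $t\neq0$, surgery multiplies the order of $H_1$ by $|t|$. If $t=0$, the new $H_1$ has rank one, and its quotient by the class of the dual knot is $H_1(M;\Z)/\eta$. Its torsion subgroup therefore embeds in $H_1(M;\Z)/\eta$. In both cases the torsion subgroup becomes smaller, and we conclude by induction.

(2) After multiplying by an integer we have $u\in A_\Z$. The vector $E_{12}+E_{21}$ has invertible norm. Let $\lambda\in\End(V_\Z)$ multiply it by $u$ and fix its orthogonal complement. Then $\lambda$ is self-adjoint and $\det\lambda=u$. Apply Lemma \ref{lem:surgery} to a $1$-framed unknot in a ball, with $b=0$ and $c(w)=(\lambda w,w)$. We obtain an everywhere \'etale family on a homology sphere $M_1$.

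The knot is null-homotopic, so $W$ is simple homotopy equivalent to $M\vee S^2$ relative to $M$. The composite $h\colon M_1\to W\to M$ has degree one. Both the kernel of $C_*(W;V_y)\to C_*(M;V_y)$ and the complex $C_*(W,M_1;V_y)$ are $V_y[2]$, with its preferred basis. The map from the first to the second is the intersection form $\lambda_y$, and its cone is the cone of $h_*$. So $h_*$ is a quasi-isomorphism with torsion $\pm u(y)^{\pm1}$. By Remark \ref{rem:torsion}, $\tau_{M_1}/\tau_M=\pm u^{\pm1}$.

By the main theorem of \cite{AKMR}, every $3$-manifold $M_1$ is invertibly $\Z[\pi_1M_1]$-homology cobordant to a hyperbolic manifold $M'$. Invertibility embeds the cobordism in $M_1\times[0,1]$. Projecting gives a degree one map $h'\colon M'\to M_1$ which is an isomorphism on homology with coefficients in $\Z[\pi_1M_1]$. So $M'$ is a homology sphere. A degree one map is onto on fundamental groups, so we can pull back the family. The result is \'etale everywhere and has the same $s$.

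It remains to see that $\tau_{M'}/\tau_{M_1}$ is locally constant. It is the determinant in $V_y$ of an element of the Whitehead group of $\pi_1M_1$. That fundamental group is a free product of finite groups and of groups of closed aspherical $3$-manifolds. Whitehead groups are additive for free products \cite{Sta}, and they vanish for the aspherical factors \cite{AFW}. For a finite factor, the determinant depends only on the isomorphism class of the restriction of $V_y$ to that factor. This class is locally constant in $y$.
\end{proof}

\section{Proof of universality}

\begin{strat}
The proof of Theorem \ref{thm:main} has four steps.
\begin{enumerate}
\item Reduce to an affine scheme $X$ and apply Theorem \ref{thm:K3}.
\item Do the tautological surgery over a space of quadratic forms $Z\to X$, and compute the fibres of its \'etale locus.
\item Pass to a double cover which trivialises the orientation line bundle. A second surgery turns an affine bundle over it into a union of components.
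\item Match the orientations using Proposition \ref{prop:improve}.
\end{enumerate}
\end{strat}

The computation of fibres rests on the following lemma. Let $\LG_r$ be the Grassmannian of Lagrangian subspaces in a symplectic space of dimension $2r$, and let $\Lambda$ be its tautological bundle.

\begin{lem}\label{lem:SpO}
Let $r\geq3$ and $e\geq0$. Let $\Phi_e\to\LG_r(\C)$ be the bundle of nondegenerate quadratic forms on $\C^e\oplus\Lambda$. Then $\Phi_e$ is connected, $\pi_1\Phi_e=\Z/2$, and $\det\Lambda$ is topologically nontrivial on $\Phi_e$. The universal cover of $\Phi_e$ has the rational homology of a point in degrees at most $r-2$.
\end{lem}

\begin{proof}
We have $\LG_r(\C)=\mathrm{Sp}(r)/\mathrm U(r)$, and the fibre of $\Phi_e$ retracts onto $\mathrm U(r+e)/\mathrm O(r+e)$. In particular $\Phi_0\simeq\mathrm{Sp}(r)/\mathrm O(r)$. Adding the standard form on $\C^e$ gives a map $\Phi_0\to\Phi_e$. It is $(r-1)$-connected on fibres, hence $(r-1)$-connected. So it suffices to treat $e=0$.

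The universal cover of $\mathrm{Sp}(r)/\mathrm O(r)$ is the double cover $\mathrm{Sp}(r)/\mathrm{SO}(r)$. The bundle $\det\Lambda$ is the associated flat line bundle. Its first Chern class is the Bockstein of the nonzero class in $H^1(\Phi_0;\Z/2)$. This is nonzero because $H^1(\Phi_0;\Z)=0$.

The map $\B\mathrm{SO}\to\B\mathrm{Sp}$ sends a real bundle $E$ to $E\otimes\mathbb H$, whose underlying complex bundle is $E_\C\oplus E_\C$. The rational cohomology rings of both spaces are polynomial on the even components of the Chern character, and the map multiplies these by $2$. So it is a rational equivalence. Degrees at most $r-2$ are in the stable range, so $\pi_i(\mathrm{Sp}(r)/\mathrm{SO}(r))$ is finite for $i\leq r-2$. The rational Hurewicz theorem finishes the proof.
\end{proof}

\subsection{Step 1: Reduction to an affine scheme}
Write $\fX=[R/G]$ with $G\subset\GL_n$. Let $T$ be the variety of $n$-frames in a vector space of large dimension, so that $T$ is $m$-connected. The homogeneous space $T/G$ is quasi-projective. Since the action on $R$ is linearised, $(R\times T)/G$ is a quasi-projective scheme, and it maps to $\fX$ with fibre $T$. By \cite{Jou} there is an affine bundle over it with affine total space.

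In view of Lemma \ref{lem:acyclic}, we may therefore replace $\fX$ by an affine d-critical scheme, with the pulled back orientation. This scheme descends to a d-critical scheme $(X,s)$ over a number field $k\subset\C$. Write $X=\Spec A$, and let $L$ be the line bundle of the orientation of $X\otimes_k\C$. For each large $N$, Theorem \ref{thm:K3} gives a family $(M_0,\rho_0)$ over $A$ with $\cs(M_0,\rho_0)=s$.

\subsection{Step 2: The tautological surgery}
Let $\cN$ be the module \eqref{eq:conormal} for $M_0$. Choose a finitely generated free $A$-module $P$ and a map $b\colon P\to Z_1(M_0;V)$ whose homology classes generate $\cN$. Put $r=m+3$, and let
\[
Z_0\to X\times\LG_r
\]
be the total space of the vector bundle of all quadratic forms on $F=P\oplus\Lambda$. By Lemma \ref{lem:jou} there is a composite of affine bundles $Z\to Z_0$ with $Z=\Spec B$ affine and
\begin{equation}\label{eq:K0}
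[\Omega_{Z/X}]-[\Lambda]\in\Z[\mathcal O_Z].
\end{equation}
Extend $b$ by zero on $\Lambda$, and let $c$ be the tautological quadratic form on $F$. This is a surgery datum over $B$. By Proposition \ref{prop:surgery} there is a family $(M_1,\rho_1)$ over $B$ with $\cs(M_1,\rho_1)=s|_Z$, which is \'etale exactly where the datum is effective. The section $s|_Z$ is d-critical because $Z\to X$ is smooth. So by Proposition \ref{prop:component} the effective locus is an open subscheme $Z^\circ\subset Z$.

We compute the fibre of $Z^\circ$ over a complex point $x$ of $X$. Condition (1) of Definition \ref{def:datum} holds everywhere, because $P\to H_1(M_0;V)\to\Omega_A\to0$ is exact. Put $P_x^\circ=\ker(P_x\to H_1(M_0;V_x))$. At a point $y$ over $x$ we have
\[
F_y^\circ=P_x^\circ\oplus\Lambda_y,\qquad q_y=\beta_x\circ b+c|_{F_y^\circ}.
\]
The term $\beta_x\circ b$ depends only on $x$, while $c$ runs over all quadratic forms. Hence $y\mapsto(\Lambda_y,q_y)$ exhibits the fibre $Z_x^\circ$ as a composite of affine bundles over $\Phi_e$, where $e=\dim P_x^\circ$. The number $e$ depends on $x$, but the conclusions of Lemma \ref{lem:SpO} do not.

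\subsection{Step 3: A union of connected components}
The pulled back orientation on $Z^\circ\otimes_k\C$ has line bundle
\[
L_Z=L\otimes\det\Omega_{Z/X}\cong L\otimes\det\Lambda ,
\]
by \eqref{eq:K0}. Its square is the virtual canonical bundle, which is trivialised by $\tau_{M_1}$. The square roots of $\tau_{M_1}$ in $L_Z$ form an \'etale double cover on which $L_Z$ is trivial.

On each fibre $Z_x^\circ$ we have $L_Z\cong\det\Lambda$, which is nontrivial by Lemma \ref{lem:SpO}. So the double cover is nontrivial on each fibre, and there it is the universal cover. Finite \'etale covers descend from $\C$ to $\Qb$. After enlarging $k$ we therefore get a quasi-affine $k$-scheme $\widetilde Z$, \'etale over $Z^\circ$, such that
\[
\widetilde Z\otimes_k\C\to X\otimes_k\C
\]
is $m$-acyclic, again by Lemma \ref{lem:SpO}.

By Lemma \ref{lem:jou} there is a composite of affine bundles $\Spec B'\to\widetilde Z$ with $\Omega_{B'/B}$ stably free. Put $Y=\Spec(B'\otimes_k\C)$. Then $p\colon Y\to X\otimes_k\C$ is $m$-acyclic, and the pulled back orientation on $Y$ has trivial line bundle.

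By Rosenlicht's theorem, the units on a reduced scheme of finite type over $\Qb$ form a finitely generated group modulo locally constant functions, and this group does not grow on extension to $\C$. We enlarge $k$ once more, and extend $B'$ accordingly, so that
\begin{equation}\label{eq:units}
\text{every unit on }Y_{\mathrm{red}}\text{ is a locally constant multiple of a unit of }B' .
\end{equation}

The map $B\to B'$ is smooth, and $\Spec B'$ maps into $Z^\circ$. So the zero surgery datum for $(M_1,\rho_1)$ over $B'$ is effective everywhere. Proposition \ref{prop:surgery} gives a family over $B'$ which is \'etale everywhere and whose section $\cs$ is the pullback of $s$.

\subsection{Step 4: Matching the orientations}
By Proposition \ref{prop:improve}(1) we may assume that this family lives on an integral homology sphere $M_2$. The orientation pulled back from $X$ is given by a trivialisation $\vartheta$ of $K_Y$. By \eqref{eq:units}, the ratio $\vartheta/\tau_{M_2}$ is a locally constant multiple of some unit $u$ of $B'$.

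Apply Proposition \ref{prop:improve}(2) to $u$. We obtain an everywhere \'etale family on a hyperbolic integral homology sphere $M$, such that $\vartheta/\tau_M$ is a locally constant multiple of $1$ or of $u^2$. In either case it is a square, so the two orientations of $Y$ are isomorphic. The two d-critical structures agree by construction. Finally, $Y$ is open and closed in $\Spec B'_\C$. So $Y\times\B\mu_N$ is open and closed in $\Loc_N(M)$ by Proposition \ref{prop:component}. Together with \eqref{eq:pullback}, this proves Theorem \ref{thm:main}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:coh}]
The complex $\varphi_{\fX}$ lies in degrees $\geq a$ for some $a$. Take $m\geq j-a$, and apply Theorem \ref{thm:main} and Lemma \ref{lem:acyclic}. The d-critical structure and the orientation of $Y\times\B\mu_N$ are pulled back from $Y$, so the two have the same DT cohomology. This cohomology is a direct summand of that of $\Loc_N(M)$, because the substack is open and closed. The DT cohomology of a scheme vanishes in large degrees, which gives the last claim.
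\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bad}]
For (2), give $X$ the zero d-critical structure and its standard orientation, and take $m=2\dim X$. The scheme $Y$ is smooth and connected, and $p^*$ is a morphism of mixed Hodge structures. It is bijective in degrees at most $m$ by Lemma \ref{lem:acyclic}.

For (1), let $X$ be the critical locus of $f=x^2y^2$ on $\mathbb A^2$, with its standard orientation, so that $\varphi_X=\varphi_f$. A nearby fibre of $f$ has the two components $xy=\pm\sqrt t$. Hence $\varphi_f$ restricts to $\Q[1]$ on each punctured coordinate axis, and its stalk at the origin has dimension one in degree $-1$. If $\varphi_f$ were semisimple, the shifted constant sheaves on both axes would be summands, and this dimension would be at least two. So $\varphi_f$ is not semisimple.

The map $p$ is smooth with connected fibres, so $p^*[d]$ is exact and fully faithful on perverse sheaves \cite[4.2.5]{BBD}. Hence $\varphi_M|_Y$ is a perverse sheaf which is not semisimple. It is the restriction to $Y$ of the direct image of $\varphi_M$ on the character variety.
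\end{proof}

\begin{thebibliography}{BDIKP}

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[AKMR]{AKMR} D. Auckly, H. J. Kim, P. Melvin, D. Ruberman, \emph{Equivariant hyperbolization of 3-manifolds via homology cobordisms}, arXiv:1804.03777.

\bibitem[BMS]{BMS} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ ($n\geq3$) and $\mathrm{Sp}_{2n}$ ($n\geq2$)}, Publ. Math. IH\'ES 33 (1967).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BBBJ]{BBBJ} O. Ben-Bassat, C. Brav, V. Bussi, D. Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. 19 (2015).

\bibitem[BL]{BL} J. Bernstein, V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, 1994.

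\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, T. P\u{a}durariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[CS]{CS} S. Cappell, J. Shaneson, \emph{The codimension two placement problem and homology equivalent manifolds}, Ann. of Math. 99 (1974).

\bibitem[CHSW]{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008).

\bibitem[Det]{Det} R. Detcherry, \emph{Small Seifert 3-manifolds with non-reduced $\SL_2(\C)$-character scheme}, arXiv:2602.08760.

\bibitem[EM]{EM} E. Elmanto, M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.

\bibitem[GS]{GS} S. Gunningham, P. Safronov, \emph{Skein modules via perverse sheaves}, arXiv:2612.40928.

\bibitem[Jou]{Jou} J.-P. Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, Lecture Notes in Math. 341, 1973.

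\bibitem[Joy]{Joy} D. Joyce, \emph{A classical model for derived critical loci}, J. Differential Geom. 101 (2015).

\bibitem[JU]{JU} D. Joyce, M. Upmeier, \emph{Orientation data for moduli spaces of coherent sheaves over Calabi--Yau 3-folds}, Adv. Math. 381 (2021).

\bibitem[KM]{KM} M. Kapovich, J. Millson, \emph{On representation varieties of 3-manifold groups}, Geom. Topol. 21 (2017).

\bibitem[Kau]{Kau} \v{S}. Kaubrys, \emph{Cohomological Donaldson--Thomas theory for local systems on the 3-torus}, arXiv:2409.16013.

\bibitem[KeM]{KeM} M. Kervaire, J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem[KPS]{KPS} T. Kinjo, H. Park, P. Safronov, \emph{Cohomological Hall algebras for 3-Calabi--Yau categories}, arXiv:2406.12838.

\bibitem[NS]{NS} F. Naef, P. Safronov, \emph{Torsion volume forms}, arXiv:2308.08369.

\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).

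\bibitem[Rap]{Rap} I. Rapinchuk, \emph{On the character varieties of finitely generated groups}, Math. Res. Lett. 22 (2015).

\bibitem[Saf]{Saf} P. Safronov, \emph{Quasi-Hamiltonian reduction via classical Chern--Simons theory}, Adv. Math. 287 (2016).

\bibitem[Sta]{Sta} J. Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. 82 (1965).

\bibitem[TV]{TV} B. To\"en, G. Vezzosi, \emph{Alg\`ebres simpliciales $S^1$-\'equivariantes, th\'eorie de de Rham et th\'eor\`emes HKR multiplicatifs}, Compos. Math. 147 (2011).

\bibitem[Tot]{Tot} B. Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. 67, 1999.

\bibitem[Wall]{Wall} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, AMS, 1999.

\end{thebibliography}
\end{document}
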